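\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{appthm}{Theorem}
\renewcommand{\theappthm}{\Alph{appthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[C*-algebras with a unique trace]{The isomorphism relation for simple C*-algebras with a unique trace}
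\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that isomorphism of unital simple separable nuclear C$^*$-algebras with a unique trace is a complete orbit equivalence relation, even with the Elliott invariant held fixed. The same is true of the simple exact $\cZ$-stable C$^*$-algebras that share the Elliott invariant of any given unital simple separable nuclear $\cZ$-stable one. In particular, it is true of the simple subalgebras of the CAR algebra of real rank zero, and of the simple exact $\cO_2$-absorbing algebras.
\end{abstract}

\maketitle

\section{Introduction}

A classification theorem replaces the isomorphism problem for one kind of object with the isomorphism problem for another. Descriptive set theory makes this precise: for equivalence relations $E$ and $F$ on standard Borel spaces, a \emph{Borel reduction} of $E$ to $F$ is a Borel map $\Theta$ satisfying
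\[
xEy\iff \Theta(x)F\Theta(y).
\]
Two levels of the resulting hierarchy concern us. The lower one consists of the relations that are \emph{classifiable by countable structures} (CCS), meaning that they reduce to isomorphism of countable graphs. At the upper one are the \emph{complete} orbit equivalence relations, those to which the orbit equivalence relation of every Borel action of a Polish group reduces. By Hjorth's theory of turbulence \cite{Hj}, a complete relation is not CCS.

Elliott, Farah, Paulsen, Rosendal, Toms and T\"ornquist \cite{EFPRTT} showed that isomorphism of separable C$^*$-algebras reduces to an orbit equivalence relation. They asked whether it is complete, and whether its complexity grows in passing from nuclear to exact algebras. Sabok \cite{Sa}, strengthening \cite{FTT1}, proved completeness already for simple AI algebras, and Zielinski \cite{Zi} proved it for homeomorphism of compact metrizable spaces, and hence for commutative algebras.

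Sabok's algebras are classified by their Elliott invariants, and all of their complexity lies in the trace simplex. His theorem therefore does not distinguish classifiable algebras from the others. Recall that unital simple separable nuclear C$^*$-algebras which absorb the Jiang--Su algebra $\cZ$ and satisfy the UCT are classified by K-theory and traces (see \cite{CGSTW} for this theorem and its history). If such an algebra has at most one trace, or has real rank zero, then its invariant is a countable structure, which can be computed in a Borel way \cite{FTT2}. It is known that the theorem fails without $\cZ$-stability \cite{Ro03,To1,To2} and without nuclearity \cite{Da}, and a monotracial simple AH algebra need not even be isomorphic to its opposite \cite{Mo}. These examples leave open the possibility that a larger countable invariant would repair it. We show that dropping either hypothesis produces the greatest complexity that \cite{EFPRTT} allows, with no contribution from traces or K-theory.

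Call a class of separable C$^*$-algebras \emph{complete} if there is a Borel reduction of a complete orbit equivalence relation to isomorphism that takes its values in the class. By a trace we mean a tracial state.

\begin{theorem}\label{T1}
Each of the following classes of unital simple separable C$^*$-algebras is complete:
\begin{enumerate}
\item The AH algebras with a unique trace, and even those with one particular Elliott invariant.
\item For any given unital simple separable nuclear $\cZ$-stable C$^*$-algebra $C$, the $\cZ$-stable subalgebras of $C$ that are KK-equivalent to $C$ and have the Elliott invariant of $C$.
\item The subalgebras of the CAR algebra that have its Elliott invariant, real rank zero and stable rank one.
\item The purely infinite exact algebras $A$ such that $A\otimes\cO_2\cong A$.
\end{enumerate}
\end{theorem}

\noindent By \cite{EFPRTT}, isomorphism of all separable C$^*$-algebras reduces to isomorphism within each class. So no Borel invariant of less than maximal complexity, and in particular no countable one, will classify any of them when added to the Elliott invariant. Part (2) shows that the complexity does grow from nuclear to exact algebras once the Elliott invariant is fixed. Indeed, if $C$ satisfies the UCT then the class in (2) has exactly one nuclear member up to isomorphism, as does the class in (4).

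Part (1) comes from Theorem \ref{t.ah}, which concerns a variant of Villadsen's algebras of the second type \cite{Vi}. Like Elliott, Li and Niu \cite{ELN2}, we use Euler classes to make off-diagonal matrix entries vanish simultaneously. The new ingredient is a family of two-valued measures on the projections, which every isomorphism must permute. Parts (2--4) come from Theorem \ref{t.ex}, whose construction descends from those of Goodearl \cite{Go} and Dadarlat \cite{Da}. The invariant used there is the kernel of the map from the maximal to the minimal tensor product with the reduced algebra of a Kazhdan group. This ideal, and the fact that it ignores nuclear summands of connecting maps, were used by Moradi to distinguish simple exact algebras from their opposites (see the account in \cite[\S5]{Mo}). For a reduction one must also know that homeomorphic inputs give isomorphic algebras, and both of our constructions are designed to ensure this.

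\section{Villadsen algebras with marked points}\label{s.ah}

\begin{definition}
A \emph{seed} is a compact metrizable space $K$ with a distinguished closed contractible subset $K_*$, such that $D_K=K\setminus K_*$ is a countably infinite set of isolated points. Its \emph{boundary} is $\partial K=\overline{D_K}\setminus D_K$. Two seeds $K$ and $L$ are \emph{isomorphic} if some homeomorphism $K\to L$ carries $K_*$ onto $L_*$.
\end{definition}

By compactness, every neighbourhood of $K_*$ contains all but finitely many points of $D_K$. We will associate a C$^*$-algebra $A(K)$ to each seed and prove the following.

\begin{theorem}\label{t.ah}
Let $K$ and $L$ be seeds.
\begin{enumerate}
\item $A(K)$ is a unital simple separable AH algebra with a unique trace.
\item If $K$ and $L$ are isomorphic, then $A(K)\cong A(L)$.
\item $A(K)$ and $A(L)$ have isomorphic Elliott invariants and isomorphic Murray--von Neumann semigroups.
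\item If $A(K)\cong A(L)$, then $\partial K$ and $\partial L$ are homeomorphic.
\end{enumerate}
\end{theorem}

\subsection{The construction}
We first fix data that do not depend on the seed. Put
\[
m_0=1,\qquad N_n=m_0+\dots+m_n,\qquad m_{n+1}=(n+2)N_n.
\]
For integers $\ell_j$ to be chosen shortly, let $Y_n=\prod_{j=1}^n\bbC P^{\ell_j}$ and $Y=\prod_{j\ge1}\bbC P^{\ell_j}$, with $Y_0$ a point. Pullbacks along coordinate projections are suppressed from the notation. Let $\eta_j$ be the tautological line bundle on the $j$th factor, let $\eta_0$ be the trivial line bundle, and put
\[
R_j=\eta_j\otimes\bbC^{m_j},\qquad E_n=R_0\oplus\dots\oplus R_n.
\]
Let $B_n$ be the C$^*$-algebra of continuous sections of $\End(E_n)$ over $Y_n$. It is a finitely generated module over the finitely generated C$^*$-algebra $C(Y_n)$, so it is generated by some finite number $g_n$ of self-adjoint elements. We take $2\le g_0\le g_1\le\cdots$. Since $B_{j-1}$ depends only on $\ell_1,\dots,\ell_{j-1}$, we can choose the $\ell_j$ recursively so that
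\begin{equation}\label{e.growth}
\sum_{j\ge1}\frac{2g_{j-1}N_j^2}{\ell_j}\le\frac18.
\end{equation}

A \emph{scheme} for a seed $K$ consists of an enumeration $d_0,d_1,\dots$ of $D_K$ and sets $F_n\subseteq K\times Y_n$ with two properties. First, $F_n$ has exactly $n+2$ points, one over each of $d_0,\dots,d_n$ and one over $K_*$. Second, for every $n$ the image of $\bigcup_{k\ge n}F_k$ in $K\times Y_n$ is dense. For instance, if $(\kappa_n,y_n)$ is a sequence in $K_*\times Y$ all of whose tails are dense, and $\bar y_n$ is the image of $y_n$ in $Y_n$, one can take
\begin{equation}\label{e.scheme}
F_n=\{d_0,\dots,d_n,\kappa_n\}\times\{\bar y_n\}.
\end{equation}

Given a scheme, let $A_n=C(K)\otimes B_n$. Let $\rho_n\colon A_n\to M_{m_{n+1}}(\bbC)$ be the direct sum of the evaluations $\ev_x$, $x\in F_n$, written in some orthonormal bases. Using $E_{n+1}=E_n\oplus R_{n+1}$, define a unital embedding
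\[
\varphi_n\colon A_n\to A_{n+1},\qquad \varphi_n(a)=a\oplus\bigl(1_{\eta_{n+1}}\otimes\rho_n(a)\bigr).
\]
Let $A(K)$ be the inductive limit. The composite maps $\varphi_{n,l}\colon A_n\to A_l$ satisfy
\begin{equation}\label{e.comp}
\varphi_{n,l}(a)=a\oplus\bigoplus_{k=n}^{l-1}1_{\eta_{k+1}}\otimes\rho_k\varphi_{n,k}(a).
\end{equation}
In particular, if $x\in K\times Y_l$ has image $\bar x\in K\times Y_n$, then
\begin{equation}\label{e.fibre}
\ev_x\circ\varphi_{n,l}\cong\ev_{\bar x}\oplus\sigma_{n,l},
\end{equation}
where the representation $\sigma_{n,l}$ does not depend on $x$ and contains the evaluation at every point in the image of $F_n\cup\dots\cup F_{l-1}$.

\begin{proof}[Proof of Theorem \ref{t.ah}.(1)]
Let $a\in A_n$ be nonzero. By \eqref{e.fibre} and density, $\varphi_{n,l}(a)$ vanishes nowhere for large $l$, and is therefore full in $A_l$. So $A(K)$ is simple. Every trace on $A_l$ is an average of normalized traces of evaluations. By \eqref{e.fibre}, the restrictions to $A_n$ of two such traces differ in norm by at most $2N_n/N_l$. Thus $A(K)$ has at most one trace, and it has one by compactness.
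\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ah}.(2)]
We must show that two schemes for the same seed give isomorphic limits. Mark the objects belonging to the second scheme with primes. We claim that for every finite $\cG\subseteq A_n$ and $\e>0$ there is $m>n$ such that, for all $l>m$, some unitary $u\in A_l$ satisfies
\begin{equation}\label{e.claim}
\|u\,\varphi'_{m,l}\varphi_{n,m}(a)\,u^*-\varphi_{n,l}(a)\|\le\e\qquad(a\in\cG).
\end{equation}

For representations of $A_n$, write $\sigma\approx\sigma'$ if a unitary conjugate of $\sigma$ is within $\e$ of $\sigma'$ on $\cG$. This relation is preserved by direct sums. Fix metrics on $K$ and $Y_n$ and give the product the maximum metric. Choose $\delta>0$ so that $\ev_x\approx\ev_{x'}$ whenever $\dist(x,x')<3\delta$. Let $D_0$ be the finite set of points at distance at least $\delta$ from $K_*$. Call the singletons of $D_0$, and the set $K\setminus D_0$, the \emph{pieces} of $K$. As $K_*$ and $Y_n$ are connected, two points of $K\times Y_n$ over the same piece are joined by a finite chain with steps smaller than $\delta$.

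Choose $m$ so large that $D_0$ lies among the first $m$ points of both enumerations, and the image $\Sigma$ of $F_n\cup\dots\cup F_{m-1}$ is $\delta$-dense in $K\times Y_n$. Suppose that $x,x'\in K\times Y_m$ lie over the same piece. Then there is a chain $\bar x,s_1,\dots,s_p,\bar x'$ with steps smaller than $3\delta$ in which the $s_i$ are distinct points of $\Sigma$. Comparing summands in order gives
\[
\ev_{\bar x}\oplus\ev_{s_1}\oplus\dots\oplus\ev_{s_p}\approx\ev_{s_1}\oplus\dots\oplus\ev_{s_p}\oplus\ev_{\bar x'},
\]
so by \eqref{e.fibre},
\begin{equation}\label{e.piece}
\ev_x\circ\varphi_{n,m}\approx\ev_{x'}\circ\varphi_{n,m}.
\end{equation}

For $k\ge m$ consider the representations $\pi_k=\rho_k\varphi_{m,k}$ and $\pi'_k=\rho'_k\varphi'_{m,k}$ of $A_m$. By \eqref{e.comp}, $\pi_k$ is the sum of the evaluations at the images of the points of $F_k$ and of $k+2$ copies of $\pi_m\oplus\dots\oplus\pi_{k-1}$, and similarly for $\pi'_k$. The sets $F_k$ and $F_k'$ have equally many points over each piece. By induction, $\pi_k$ and $\pi'_k$ contain equally many evaluations over each piece. Hence $\pi_k\varphi_{n,m}\approx\pi'_k\varphi_{n,m}$ by \eqref{e.piece}. The unitary matrices witnessing this act on the bundles $R_{k+1}$. Their direct sum, together with the identity of $E_m$, is a unitary satisfying \eqref{e.claim}.

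Now apply the claim to the two schemes alternately. Because $m$ does not depend on $l$, we obtain $n_1<n_2<\cdots$ such that the maps
\[
\varphi_{n_1,n_2},\quad\varphi'_{n_2,n_3},\quad\varphi_{n_3,n_4},\quad\dots,
\]
corrected by inner automorphisms, form an approximate intertwining of the two systems. The limits are isomorphic by Elliott's theorem \cite[\S2.3]{RoBook}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ah}.(3)]
The quotient $S=K/K_*$ is a convergent sequence, and as a seed it does not depend on $K$. A scheme for $K$ projects to a scheme for $S$, and the inclusions $C(S)\otimes B_n\subseteq C(K)\otimes B_n$ then define a unital embedding $A(S)\to A(K)$.

Let $K_i=K_*\cup\{d_0,\dots,d_i\}$. For each $j$ fix a point of $K_*$ nearest to $d_j$, and retract $K$ onto $K_i$ by sending each $d_j$ with $j>i$ to that point. This identifies the algebras $C(K_i)$ with an increasing sequence of subalgebras of $C(K)$ with dense union. The union of the subalgebras $C(K_i/K_*)$ is dense in $C(S)$, and each inclusion $C(K_i/K_*)\subseteq C(K_i)$ is a homotopy equivalence. By continuity and homotopy invariance, $A(S)\to A(K)$ induces isomorphisms of Murray--von Neumann semigroups and of $K_1$-groups. It preserves the unit and the unique trace, so it induces an isomorphism of Elliott invariants.
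\end{proof}

The same argument shows that every projection in $A_n=C(K,B_n)$ is unitarily equivalent to one that is locally constant on $K$.

\subsection{Light projections}
We use \v Cech cohomology with rational coefficients, and write $e(V)$ for the top Chern class of a complex vector bundle $V$, with $e(0)=1$. If $t_j=c_1(\eta_j)$, then
\[
H^*(Y)=\bbQ[t_1,t_2,\dots]/(t_j^{\ell_j+1}:j\ge1).
\]
Give the monomial $\prod t_j^{b_j}$ the \emph{weight} $\sum b_j/\ell_j$. For $c\in H^*(Y)$ let $w(c)$ be the least weight of a nonzero monomial occurring in $c$, with $w(0)=\infty$. Clearly $w(c+c')\ge\min\{w(c),w(c')\}$ and $w(cc')\ge w(c)+w(c')$. Moreover,
\begin{equation}\label{e.val}
w(c)+w(c')\le1\quad\Longrightarrow\quad w(cc')=w(c)+w(c').
\end{equation}
Indeed, the parts of least weight have a nonzero product in the polynomial ring, and the monomials of weight at most $1$ are linearly independent in $H^*(Y)$.

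\begin{lemma}\label{l.zero}
Let $Z$ be the common zero set of countably many continuous sections $s_i$ of complex vector bundles $V_i$ over $Y$. If $c\in H^*(Y)$ and
\[
w(c)+\sum_i w(e(V_i))\le1,
\]
then $c|_Z\ne0$. In particular, $Z$ is not empty.
\end{lemma}

\begin{proof}
Suppose that $c|_Z=0$. By continuity of \v Cech cohomology, $c$ vanishes on the closure of an open set $O\supseteq Z$. By compactness, finitely many sections $s_1,\dots,s_k$ have no common zero outside $O$, so $e(V_1)\cdots e(V_k)$ vanishes on $Y\setminus O$. Hence $c\,e(V_1)\cdots e(V_k)=0$, contradicting \eqref{e.val}.
\end{proof}

We identify a projection in $B_n$ with its range bundle, and call it \emph{light} if its top Chern class has weight at most $1/8$.

\begin{lemma}\label{l.light}
For every projection $q\in B_n$, exactly one of $q$ and $1-q$ is light. If we put $r(q)=0$ for light $q$ and $r(q)=1$ otherwise, then $r$ is additive on orthogonal projections.
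\end{lemma}

\begin{proof}
Let $q$ and $1-q$ have ranks $a$ and $b$. Their total Chern classes multiply to $\prod_{j=1}^n(1+t_j)^{m_j}$. In degrees $2N_n$ and $2N_n-2$ this says
\[
e(q)e(1-q)=0,\qquad e(q)\,c_{b-1}(1-q)+c_{a-1}(q)\,e(1-q)=\prod_{j=1}^nt_j^{m_j},
\]
where $c_{-1}=0$. The last monomial has weight at most $1/8$ by \eqref{e.growth}, so one of the two projections is light. By the first equation and \eqref{e.val}, the top Chern class of the other has weight greater than $7/8$.

A subprojection of a light projection is light, since its top Chern class divides that of the larger one. The top Chern class of a sum of two orthogonal light projections has weight at most $1/4$, so the sum is light by the previous paragraph. Finally, if $q$ is not light then every projection orthogonal to $q$ is light. These three facts give additivity.
\end{proof}

For $\kappa\in K$ and a projection $q\in A_n=C(K,B_n)$ put $r_\kappa(q)=r(q(\kappa))$. The bundle $\varphi_n(q)(\kappa)$ is the direct sum of $q(\kappa)$ and a subbundle of the light bundle $R_{n+1}$, so $r_\kappa(\varphi_n(q))=r_\kappa(q)$. Also, $r_\kappa(q)$ depends only on the equivalence class of $q$. Thus $r_\kappa$ extends to an additive, unitarily invariant, $\{0,1\}$-valued function on all projections of $A(K)$, with $r_\kappa(1)=1$. For fixed $q$ the function $\kappa\mapsto r_\kappa(q)$ is locally constant. If $U\subseteq K$ is clopen and $1_U\in A_0=C(K)$ is its characteristic function, then $r_\kappa(1_U)=1$ exactly when $\kappa\in U$.

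By \eqref{e.comp}, for $(\kappa,y)\in K\times Y$ the formula
\[
\pi_{\kappa,y}(a)=a(\kappa,y)\oplus\bigoplus_{k\ge n}1\otimes\rho_k\varphi_{n,k}(a)\qquad(a\in A_n)
\]
defines a representation of $A(K)$ on $\bigoplus_{j\ge0}(R_j)_y$. For every $a\in A(K)$, the blocks of $\pi_{\kappa,y}(a)$ are continuous sections of the bundles $\Hom(R_i,R_j)$ over $K\times Y$, being uniform limits of such sections. Let $\xi$ be the constant unit section of $R_0$.

\begin{lemma}\label{l.two}
Let $q_1,q_2\in A(K)$ be projections with $r_{\kappa_1}(q_1)=r_{\kappa_2}(q_2)=1$. Then there is $y\in Y$ such that $\pi_{\kappa_i,y}(q_i)\xi=\xi$ for $i=1,2$.
\end{lemma}

\begin{proof}
If $q_1,q_2\in A_n$, apply Lemma \ref{l.zero} to the sections $(1-q_i(\kappa_i))\xi$ of the light bundles $1-q_i(\kappa_i)$. In general, approximate the $q_i$ by projections from the algebras $A_n$ and let $y$ be a limit point of the points so obtained. By continuity, $\langle\pi_{\kappa_i,y}(q_i)\xi,\xi\rangle=1$.
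\end{proof}

\subsection{Recovering the boundary}
The functions $r_\kappa$ were defined from an inductive system, which an isomorphism need not respect. The next lemma removes this dependence, and is the main step of the proof.

\begin{lemma}\label{l.key}
Let $L$ be a seed and let $\psi\colon B_n\to A(L)$ be any unital $*$-homomorphism. Then $r_\lambda(\psi(q))=r(q)$ for all $\lambda\in L$ and all projections $q\in B_n$.
\end{lemma}

\begin{proof}
Suppose not. Replacing $q$ with $1-q$ if necessary, we have $r(q)=0$ and $r_\lambda(\psi(q))=1$. After conjugating $\psi$ by a unitary, we may assume that $\psi(q)$ lies in a finite stage of $A(L)$.

Let $p_j\in B_n$ be the projection onto $R_j$. The bundles $\End(R_j)$ are canonically trivial, so $B_n$ contains the algebra $B^0=\bigoplus_{j\le n}M_{m_j}(\bbC)$ of constant block diagonal sections. Choose two self-adjoint generators of $B^0$, and $g_n$ self-adjoint generators of $B_n$. Let $Z$ be the set of $y\in Y$ such that:
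\begin{enumerate}
\item[(a)] $\pi_{\lambda,y}(\psi(q))\xi=\xi$;
\item[(b)] for each generator $b$ of $B^0$ and each $j\ge1$, the block of $\pi_{\lambda,y}(\psi(b))$ in $\Hom(E_{j-1},R_j)$ vanishes;
\item[(c)] for each generator $b$ of $B_n$ and each $j>n$, the block of $\pi_{\lambda,y}(\psi(b))$ in $\Hom(E_n,R_j)$ vanishes.
\end{enumerate}
Condition (a) is the vanishing of a section of a light bundle. For $i<j$, the top Chern class of $\Hom(E_i,R_j)$ contains the monomial $t_j^{N_im_j}$, so its weight is at most $N_j^2/\ell_j$. By \eqref{e.growth}, the bundles in (b) and (c) contribute a total weight of at most $1/8$. As $q$ is light, Lemma \ref{l.zero} gives
\begin{equation}\label{e.nonzero}
e(q)|_Z\ne0.
\end{equation}

Let $y\in Z$. By (c), the space $(E_n)_y$ reduces $\pi_{\lambda,y}\circ\psi$, and we obtain a unital $*$-homomorphism $\sigma_y\colon B_n\to\End(E_n)_y$. All irreducible representations of $B_n$ have dimension $N_n$. So $\sigma_y$ is evaluation at a unique point $g(y)\in Y_n$, followed by an isomorphism of fibres. Since $\sigma_y(b)$ is continuous in $y$ for every $b$, the map $g\colon Z\to Y_n$ is continuous, and the $\sigma_y$ define an isomorphism of algebra bundles
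\[
\sigma\colon g^*\End(E_n)\to\End(E_n)|_Z.
\]

By (b), $\sigma_y$ embeds $B^0$ into $\bigoplus_{j\le n}\End(R_j)_y$. The dimensions agree, so this embedding is onto. As the $m_j$ are distinct, $\sigma_y(p_j)=p_j(y)$ for all $j\le n$. Now $R_0$ is the trivial line bundle, so for any projection $p$ the bundle $p\End(E_n)p_0$ is isomorphic to the range of $p$. It follows that
\[
g^*R_j\cong R_j|_Z\quad(j\le n),\qquad g^*q\cong\sigma(q).
\]
Taking first Chern classes and dividing by $m_j$ gives $g^*t_j=t_j|_Z$. Hence $g^*c=c|_Z$ for every $c\in H^*(Y_n)$. By (a), $\xi$ is a nowhere vanishing section of $\sigma(q)$. Therefore
\[
e(q)|_Z=g^*e(q)=e(\sigma(q))=0,
\]
contrary to \eqref{e.nonzero}.
\end{proof}

\begin{lemma}\label{l.perm}
Let $\alpha\colon A(K)\to A(L)$ be a unital $*$-homomorphism. For each $\lambda\in L$ there is $\kappa\in K$ such that $r_\lambda\circ\alpha=r_\kappa$.
\end{lemma}

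\begin{proof}
Put $s=r_\lambda\circ\alpha$. The clopen sets $U\subseteq K$ with $s(1_U)=1$ form an ultrafilter in the algebra of clopen sets. Let $\kappa$ be a point in their intersection. We use repeatedly the following consequence of additivity: if $p$ and $p'$ are commuting projections and $s(p')=1$, then $s(p)=s(pp')$.

It suffices to prove $s(q)=r_\kappa(q)$ for a locally constant projection $q\in C(K,B_n)$. Let $U$ be a clopen neighbourhood of $\kappa$ on which $q$ is constant, and let $z=1_U\otimes1\in A_n$. Lemma \ref{l.key}, applied to the restriction of $\alpha$ to $1\otimes B_n$, shows that $s(1\otimes p)=r(p)$ for every projection $p\in B_n$. In particular $s(1\otimes p_0)=1$, where $p_0$ is the projection onto $R_0$. Both $z$ and $\varphi_{0,n}(1_U)$ commute with $1\otimes p_0$, and their products with it are equal. So $s(z)=s(1_U)=1$, and
\[
s(q)=s(zq)=s\bigl(z(1\otimes q(\kappa))\bigr)=s(1\otimes q(\kappa))=r(q(\kappa))=r_\kappa(q).\qedhere
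\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ah}.(4)]
Give $\{r_\kappa:\kappa\in K\}$ the topology of pointwise convergence. The projections $1_{\{d\}}$ show that the $r_d$, $d\in D_K$, are distinct isolated points. By local constancy, all $\kappa\in K_*$ give the same function, and it is the limit of the $r_d$.

Let $\alpha\colon A(K)\to A(L)$ be an isomorphism. By Lemma \ref{l.perm} for $\alpha$ and $\alpha^{-1}$, composition with $\alpha$ is a homeomorphism from $\{r_\lambda:\lambda\in L\}$ onto $\{r_\kappa:\kappa\in K\}$. So there is a bijection $h\colon D_L\to D_K$ with $r_d\circ\alpha=r_{h(d)}$, and $h^{-1}$ is the bijection associated to $\alpha^{-1}$.

We show that $h$ is uniformly continuous. Let $f\in C(K)=A_0$, and define a continuous function on $L\times Y$ by
\[
\Phi(\lambda,y)=\langle\pi_{\lambda,y}(\alpha(f))\xi,\xi\rangle.
\]
Let $d,d'\in D_L$. We have $r_d(\alpha(1_{\{h(d)\}}))=1$, and likewise for $d'$. Lemma \ref{l.two} provides a single $y\in Y$ such that
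\[
\pi_{d,y}(\alpha(1_{\{h(d)\}}))\xi=\xi,\qquad\pi_{d',y}(\alpha(1_{\{h(d')\}}))\xi=\xi.
\]
Since $f1_{\{h(d)\}}=f(h(d))1_{\{h(d)\}}$, we get $\Phi(d,y)=f(h(d))$, and similarly $\Phi(d',y)=f(h(d'))$. Thus
\[
|f(h(d))-f(h(d'))|\le\sup_{y\in Y}|\Phi(d,y)-\Phi(d',y)|.
\]
As $L\times Y$ is compact, $f\circ h$ is uniformly continuous. This holds for every $f\in C(K)$, so $h$ is uniformly continuous, and by symmetry so is $h^{-1}$. Hence $h$ extends to a homeomorphism $\overline{D_L}\to\overline{D_K}$, which carries $\partial L$ onto $\partial K$.
\end{proof}

\section{Subalgebras of the Jiang--Su algebra}\label{s.ex}

Let $Q=[0,1]^\bbN$ be the Hilbert cube, with product measure $\mu$, and let $Q_0$ be the face $\{x:x_0=0\}$. Unadorned tensor products are minimal. Let $\Gamma=\mathrm{SL}_3(\bbZ)$ and $\cR=C^*_r(\Gamma)$. The group $\Gamma$ has property (T), and $\cR$ is exact \cite{BO} and has a unique trace \cite{BCH}. For a C$^*$-algebra $A$ put
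\[
J(A)=\ker(A\otimes_{\max}\cR\to A\otimes\cR).
\]

\begin{theorem}\label{t.ex}
There are unital subalgebras $\cZ_T\subseteq\cZ$, indexed by the closed sets $T\subseteq Q_0$, and a topological space $P$ with an open point, such that:
\begin{enumerate}
\item $\cZ_T$ is simple and $\cZ$-stable, it has a unique trace, and the unital map $\bbC\to\cZ_T$ is a KK-equivalence.
\item If $T$ and $T'$ are homeomorphic, then $\cZ_T\cong\cZ_{T'}$.
\item $\Prim J(\cZ_T\otimes C)$ is homeomorphic to $T\times P$ for every nonzero simple separable nuclear C$^*$-algebra $C$.
\end{enumerate}
\end{theorem}

The construction uses two known results. Write $\cU$ for the CAR algebra. The first is Kirchberg's theorem that every separable exact C$^*$-algebra is the quotient of a subalgebra of $\cU$ by an AF ideal \cite{Ki,Wa}. Fix such a subalgebra $G\subseteq\cU$ with quotient $\cR$. The second concerns the Razak--Jacelon algebra $\cW$. It is simple, separable, nuclear, non-unital and KK-equivalent to zero, and it absorbs matrix algebras and $\cU$ \cite{Ja}. It satisfies $\cW\otimes\cW\cong\cW$ (see \cite{Na}), and it embeds into $\cZ$ by \cite{Rob}. Since $\cW\oplus\cW\subseteq M_2(\cW)\cong\cW$, we may fix orthogonal copies $\cW_1,\cW_2\subseteq\cZ$ of $\cW$ and isomorphisms
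\[
\beta\colon\cW\to\cW\otimes\cW_1,\qquad\gamma\colon\cU\otimes\cU\otimes\cW\to\cW_2.
\]

Binary expansion gives a continuous surjection $b\colon2^\bbN\to Q$ carrying the coin-tossing measure to $\mu$. Regard $C(2^\bbN)$ as the diagonal of $\cU$, and define an embedding $j\colon C(Q)\to\cU$ by $j(f)=f\circ b$. For closed $T\subseteq Q_0$, possibly empty, put
\[
N_T=\{f\in C(Q,\cU):f(T)\subseteq G\},\qquad I_T=N_T\otimes\cW.
\]
Then $I_T\subseteq I_\varnothing=C(Q)\otimes\cU\otimes\cW$, and $\iota=\gamma\circ(j\otimes\id\otimes\id)$ embeds $I_\varnothing$ into $\cW_2$. Let $I_T^+$ be the unitization, and define a unital $*$-homomorphism $\Delta\colon I_T^+\to I_T^+\otimes\cZ$ by
\begin{equation}\label{e.delta}
\Delta(x)=(\id_{N_T}\otimes\beta)(x)+1\otimes\iota(x)\qquad(x\in I_T).
\end{equation}
The two summands take values in the orthogonal algebras $I_T\otimes\cW_1$ and $1\otimes\cW_2$. The map $\Delta$ is injective, since it is injective on the essential ideal $I_T$. Put
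\[
\cZ_T=\varinjlim\bigl(I_T^+\otimes\cZ^{\otimes n},\ \Delta\otimes\id\bigr).
\]
Each $\cZ_T$ is a unital subalgebra of $\cZ_\varnothing$, which we now identify with $\cZ$.

\begin{proof}[Proof of Theorem \ref{t.ex}.(1)]
Let $\iota^+\colon I_T^+\to\cZ$ be the unital extension of $\iota$. For $a\in I_T^+\otimes\cZ^{\otimes n}$ and $z\in\cW_2$ we have
\[
(\Delta\otimes\id)(a)\,(1\otimes z\otimes1)=1\otimes\bigl((\iota^+\otimes\id)(a)\,(z\otimes1)\bigr).
\]
The algebra $I_T^+$ acts faithfully on $\cW_2$ through $\iota^+$. So if $a\ne0$, the right side is nonzero for some $z$. It belongs to the simple unital subalgebra $1\otimes\cZ^{\otimes(n+1)}$. Thus every nonzero element becomes full at the next stage, and $\cZ_T$ is simple. It is $\cZ$-stable as an inductive limit of $\cZ$-stable algebras \cite{TW}.

Let $\tr$ be the trace of $\cZ$. It is faithful and $\cW_1\cW_2=0$, so its restriction to $\cW_1$ has norm $c<1$. Every trace on $I_T^+\otimes\cZ^{\otimes n}$ has the form $\tau\otimes\tr^{\otimes n}$. For traces $\tau,\tau'$ on $I_T^+$, formula \eqref{e.delta} gives
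\[
\bigl\|((\tau-\tau')\otimes\tr)\circ\Delta|_{I_T}\bigr\|\le c\,\bigl\|(\tau-\tau')|_{I_T}\bigr\|.
\]
Iterating, we see that $\cZ_T$ has at most one trace. Each stage has a trace, so $\cZ_T$ has one.

The algebra $I_T$ is KK-equivalent to zero because $\cW$ is. So the unital map from $\bbC$ into each stage is a KK-equivalence. By Theorem \ref{t.app} in the appendix, the same holds for $\cZ_T$ provided that there are unital completely positive maps $\Theta_k\colon I_T^+\otimes\cZ\to I_T^+$ with $\Theta_k\Delta\to\id$ pointwise.

By nuclearity of $\cW_1$ and Arveson's extension theorem, there are completely positive contractions $\theta_k\colon\cZ\to\cW_1$ converging to the identity on $\cW_1$. Compressing first by an approximate unit of $\cW_1$, we may assume that $\theta_k(\cW_2)=0$. Let $(u_k)$ be an approximate unit of $I_T$, and put
\[
\Theta_k^0(z)=(\id\otimes\beta)^{-1}\bigl((u_k\otimes1)\,(\id\otimes\theta_k)(z)\,(u_k\otimes1)\bigr).
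\]
Then $\Theta_k^0\Delta(x)\to x$ for $x\in I_T$. Let $\chi$ be the product of the canonical character of $I_T^+$ and a state of $\cZ$ vanishing on $\cW_2$. It vanishes on $\Delta(I_T)$, so $\Theta_k=\Theta_k^0+\chi(\cdot)(1-\Theta_k^0(1))$ is as required.

Finally, $\cZ_\varnothing$ is nuclear, so $\cZ_\varnothing\cong\cZ$ by the classification theorem \cite{CGSTW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ex}.(2)]
The sets $T$ and $T'$ are $\mu$-null $Z$-sets in $Q$. Every homeomorphism between $Z$-sets extends to $Q$ \cite{Ch}, so some homeomorphism $h_1$ of $Q$ carries $T$ onto $T'$. Put $\nu(B)=\mu(h_1(B))$ for Borel $B\subseteq Q$. We use the theorem of Oxtoby and Prasad \cite{OP}: if $\nu$ is a non-atomic Borel probability measure of full support on $Q$, and $T$ is a $Z$-set that is null for $\nu$ and $\mu$, then there is a homeomorphism $h_2$ of $Q$ fixing $T$ pointwise with $\nu(B)=\mu(h_2(B))$ for all $B$. The homeomorphism $h=h_1h_2^{-1}$ then preserves $\mu$ and carries $T$ onto $T'$.

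We claim that $f\mapsto j(f\circ h^{-1})$ is approximately unitarily equivalent to $j$. This is the familiar argument by the marriage theorem. Both $b$ and $b'=h^{-1}\circ b$ carry the coin-tossing measure to $\mu$. The image under $b$ of a union of $k$ cylinders of length $n$ has measure at least $k2^{-n}$, so its preimage under $b'$ meets at least $k$ such cylinders. Hence there is a permutation $s$ of these cylinders such that $b(B)\cap b'(sB)\ne\varnothing$ for each cylinder $B$. As $n\to\infty$, the corresponding permutation matrices in $M_{2^n}(\bbC)\subseteq\cU$ implement the claimed equivalence.

Let $\alpha$ be the automorphism of $I_\varnothing^+$ induced by $f\mapsto f\circ h^{-1}$. It maps $I_T^+$ onto $I_{T'}^+$. Each of our permutation matrices has the form $\exp(ia)$ with $a$ self-adjoint. If $(e_k)$ is an approximate unit of $\cW$, then $\exp(ia\otimes1\otimes e_k)$ converges strictly to $\exp(ia)\otimes1\otimes1$. Therefore $\iota\circ\alpha$ and $\iota$ are approximately unitarily equivalent by unitaries $u\in1+\cW_2$. Conjugation by $1\otimes u$ fixes $I_\varnothing\otimes\cW_1$ pointwise, and $\alpha$ intertwines the first summand of \eqref{e.delta} exactly. So $\Delta\circ\alpha$ and $(\alpha\otimes\id)\circ\Delta$ are approximately unitarily equivalent as maps $I_T^+\to I_{T'}^+\otimes\cZ$. Thus the isomorphisms $\alpha\otimes\id$ between corresponding stages commute with the connecting maps up to approximate unitary equivalence, and the limits are isomorphic \cite[\S2.3]{RoBook}.
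\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ex}.(3)]
The functor $J$ vanishes on nuclear algebras, and $J(A\otimes N)=J(A)\otimes N$ for nuclear $N$. Since $\cR$ is exact, both tensor products with $\cR$ preserve short exact sequences, and so does $J$, by the snake lemma. Both tensor products commute with inductive limits with injective connecting maps, and so does $J$.

Restriction to $T$ maps $N_T$ onto $C(T)\otimes G$ with nuclear kernel, so
\[
J(N_T)\cong C(T)\otimes J(G)\cong C(T)\otimes J(\cR).
\]
Similarly,
\[
J(I_T^+\otimes\cZ^{\otimes n})=J(I_T\otimes\cZ^{\otimes n})=J(N_T)\otimes\cW\otimes\cZ^{\otimes n}.
\]
On $I_T\otimes\cZ^{\otimes n}$ the connecting map is a sum of two $*$-homomorphisms with orthogonal ranges, so it induces the sum of the two induced maps on $J$. The second summand factors through the nuclear algebra $\cZ^{\otimes(n+1)}$ and induces zero. Hence
\[
J(\cZ_T\otimes C)\cong C(T)\otimes J(\cR)\otimes W_\infty\otimes C,\qquad W_\infty=\varinjlim(\cW\otimes\cZ^{\otimes n},\beta\otimes\id).
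\]
The algebra $W_\infty\otimes C$ is nonzero, simple and nuclear. So the primitive ideal space is $T\times P$, where $P=\Prim J(\cR)$.

It remains to find an open point of $P$. Let $v_g\in\cR$ be the canonical unitaries, and let $p\in\cR\otimes_{\max}\cR$ be the image of the Kazhdan projection under the representation $g\mapsto v_g\otimes v_g$. The left and right regular representations give a representation of $\cR\otimes_{\max}\cR$ on $\ell_2(\Gamma)$ in which every $v_g\otimes v_g$ fixes $\delta_e$, so $p\ne0$. The tensor square of the regular representation has no invariant vector, so $p\in J(\cR)$.

Let $\omega$ be a state with $\omega(p)=1$. It is unchanged when its argument is multiplied on either side by $v_g\otimes v_g$. Hence $x\mapsto\omega(x\otimes1)$ is a trace on $\cR$, necessarily the canonical one, and $\omega(v_g\otimes v_k)=\omega(v_{gk^{-1}}\otimes1)$. Thus there is only one such state, which means that $p(\cR\otimes_{\max}\cR)p=\bbC p$. The ideal generated by $p$ is therefore elementary, and its spectrum is an open point of $P$.
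\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{Compact spaces}
By \cite{Zi}, homeomorphism of nonempty compact subsets of $Q$ is Borel bireducible with a complete orbit equivalence relation. This is the relation that we reduce. As in \cite{Zi}, we begin by adding isolated points.

The Kuratowski--Ryll-Nardzewski theorem gives points $x_i\in X$, $i\in\bbN$, depending in a Borel way on the compact set $X\subseteq Q$, such that every tail of $(x_i)$ is dense in $X$. Put
\[
D_X=\{(x_i,2^{-i}):i\in\bbN\},\qquad\tilde X=(X\times\{0\})\cup D_X.
\]
Every homeomorphism $h\colon X\to X'$ extends to a homeomorphism $\tilde X\to\tilde X'$. To see this, match the indices $i$ with the indices $i'$ by going back and forth, so that the $k$th pair satisfies $\dist(h(x_i),x'_{i'})<2^{-k}$.

We use the parametrization of separable C$^*$-algebras by the norms of the rational $*$-polynomials in a generating sequence \cite[\S2]{FTT1}. To check that a family of algebras is Borel, it suffices to give generators for which these norms are Borel functions of the parameter.

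\subsection{Nuclear algebras}
Attach to $\tilde X$ the cone over $X$:
\[
K_X=\tilde X\cup\{((1-t)x,-t):x\in X,\ 0\le t\le1\}\subseteq\Omega=Q\times[-1,1].
\]
With the cone as its distinguished subset, $K_X$ is a seed whose boundary is $X$. Homeomorphic spaces give isomorphic seeds. By Theorem \ref{t.ah}, $A(K_X)\cong A(K_{X'})$ if and only if $X$ and $X'$ are homeomorphic, and these algebras all lie in the class described in Theorem \ref{T1}.(1).

To see that the assignment is Borel, fix a sequence $(k_n,y_n)$ in $\bbN\times Y$ with dense tails. Choose a dense sequence in the cone in a Borel way, let $\kappa_n$ be its $k_n$th term, and use the scheme \eqref{e.scheme}. As generators take the restrictions of fixed dense sequences in the algebras $C(\Omega,B_n)$. The formula for $\varphi_n$ also defines a map $C(\Omega,B_n)\to C(\Omega,B_{n+1})$, which depends continuously on $d_0,\dots,d_n,\kappa_n$ in the point-norm topology. A $*$-polynomial in the generators is thus represented by an element $f_X$ of a fixed algebra $C(\Omega,B_l)$, depending in a Borel way on $X$. Its norm in $A(K_X)$ is $\max_{\kappa\in K_X}\|f_X(\kappa)\|$, which is Borel. This proves Theorem \ref{T1}.(1).

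\subsection{Exact algebras}
Let $T_X$ be the cone over $\tilde X$. Using a fixed embedding of the cone over $Q\times[0,1]$ into $Q_0$, we regard $X\mapsto T_X$ as a Borel map into the compact subsets of $Q_0$. Homeomorphic spaces give homeomorphic cones. The following lemma provides a strong converse.

\begin{lemma}\label{l.cancel}
Let $P$ be a topological space with an open point. If $T_X\times P$ and $T_{X'}\times P$ are homeomorphic, then so are $X$ and $X'$.
\end{lemma}

\begin{proof}
Some open set $O\subseteq T_{X'}\times P$ is homeomorphic to $T_X$. Its projection $U\subseteq P$ is open and connected. Since $O$ is Hausdorff and is a union of open rectangles, $U$ is locally Hausdorff, so its points are closed in $U$.

The segment over a point of $D_X$ shows that $O$ has an open subset homeomorphic to $(0,1)$. Choose a nonempty open rectangle $V\times U_0$ inside it, an arc $V_1\subseteq V$, and a point $u\in U_0$. An arc in $(0,1)$ has nonempty interior, so $V_1\times\{u\}$ has nonempty interior in $T_{X'}\times P$. Hence $\{u\}$ is open, and $U=\{u\}$ by connectedness. Now $O$ is a nonempty compact open subset of the connected space $T_{X'}\times\{u\}$. So $T_X$ and $T_{X'}$ are homeomorphic.

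Call a point of $T_X$ a \emph{tip} if it corresponds to $0$ under a homeomorphism of one of its open neighbourhoods with $[0,1)$. The cone fails to be locally connected at the points over $X$ other than the vertex, and these points accumulate at the vertex. So the tips are exactly the points of $D_X$ in the base. The set of their accumulation points is $X$, which is therefore determined by $T_X$.
\end{proof}

Let $C$ be unital, simple, separable, nuclear and $\cZ$-stable, and put $C_X=\cZ_{T_X}\otimes C$. By Theorem \ref{t.ex} and Lemma \ref{l.cancel}, $C_X\cong C_{X'}$ if and only if $X$ and $X'$ are homeomorphic.

For $f\in C(Q,\cU)$ and nonempty $T$, a partition of unity argument gives
\[
\dist(f,N_T)=\max_{x\in T}\dist(f(x),G).
\]
So $T\mapsto N_T$ is Borel for the Effros Borel structure, and we can select dense sequences in $N_T$ in a Borel way. Tensoring these with fixed dense sequences in the remaining factors gives Borel generating sequences for $C_X$ inside the fixed algebra $\cZ_\varnothing\otimes C$. Thus $X\mapsto C_X$ is a Borel reduction.

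The algebra $C_X$ is simple and $\cZ$-stable, and we have inclusions
\[
1\otimes C\subseteq C_X\subseteq\cZ\otimes C\cong C.
\]
The first is a KK-equivalence, and it induces an affine homeomorphism of trace spaces because $\cZ_{T_X}$ has a unique trace. The composite inclusion induces an order isomorphism on $K_0$, since $C$ is $\cZ$-stable. Hence so does the first, and $C_X$ has the Elliott invariant of $C$. This proves Theorem \ref{T1}.(2).

For (3), take $C=\cU$. A unital simple finite $\cZ$-stable algebra has stable rank one, and it has real rank zero if it is also exact and has a unique trace whose range on $K_0$ is dense \cite{Ro04}. For (4), take $C=\cO_2$. The algebras $C_X$ are then simple, exact and $\cO_2$-absorbing, and therefore purely infinite \cite{RoBook}. \qed

\section{Concluding remarks}

(1) The two constructions react differently to tensor products. By the classification theorem, the algebras $A(K)\otimes\cZ$ are all isomorphic, so tensoring with $\cZ$ collapses a complete class to a single isomorphism type. In contrast, Theorem \ref{t.ex}.(3) and Lemma \ref{l.cancel} show that $X$ can be recovered from the tensor product of $\cZ_{T_X}$ with any nonzero simple separable nuclear algebra. In particular, parts (2--4) of Theorem \ref{T1} also hold for stable isomorphism.

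(2) We have not been able to combine parts (1) and (3) of Theorem \ref{T1}. An, Gong and Liu \cite{AGL} recently constructed a simple nuclear stably finite C$^*$-algebra of real rank zero and stable rank two, so the classification theorem does not cover all the algebras in the following question.

\begin{question}
Are the simple separable nuclear C$^*$-algebras of real rank zero classifiable by countable structures?
\end{question}

(3) Theorem \ref{T1}.(2) applies to the invariant of every unital classifiable algebra, whereas part (1) concerns a single invariant, and its proof uses projections in an essential way.

\begin{question}
Is the class of unital simple separable nuclear C$^*$-algebras with the Elliott invariant of $\cZ$ complete? What about the Elliott invariant of $\cO_2$?
\end{question}

\section*{Appendix}

The usual continuity theorem for KK-theory assumes nuclearity. We record the substitute used in the proof of Theorem \ref{t.ex}.(1).

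\begin{appthm}\label{t.app}
Let $A$ be a separable unital C$^*$-algebra, and let $A_0\subseteq A_1\subseteq\cdots$ be unital subalgebras with dense union. Suppose that each inclusion $A_n\subseteq A_{n+1}$ is a KK-equivalence, and that the identity of $A_n$ is a point-norm limit of restrictions of unital completely positive maps $A_{n+1}\to A_n$. Then the inclusion $A_0\subseteq A$ is a KK-equivalence.
\end{appthm}

\begin{proof}
Choose increasing finite sets $\cG_n\subseteq A_n$ whose union meets each $A_k$ in a dense set. Choose unital completely positive maps $\Theta_n\colon A_{n+1}\to A_n$ with $\|\Theta_n(a)-a\|\le2^{-n}$ for $a\in\cG_n$. If $m>n$ and $a\in\cG_m$, then
\[
\|\Theta_n\cdots\Theta_m(a)-\Theta_n\cdots\Theta_{m-1}(a)\|\le2^{-m}.
\]
So $\Theta_n\cdots\Theta_m$ converges pointwise on each $A_k$ as $m\to\infty$. The limit extends to a unital completely positive map $\Psi_n\colon A\to A_n$, and $\|\Psi_n(a)-a\|\le2^{1-n}$ for $a\in\cG_n$. Thus $\Psi_n\to\id_A$ pointwise.

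By \cite[\S2.4]{MN}, the existence of such maps makes the inductive system admissible, and for every separable $B$ there is then an exact sequence
\[
0\to{\varprojlim}^1KK^1(A_n,B)\to KK(A,B)\to\varprojlim KK(A_n,B)\to0.
\]
The maps in both inverse systems are isomorphisms. So the restriction $KK(A,B)\to KK(A_0,B)$ is bijective for every $B$, and the inclusion is a KK-equivalence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGL} Q. An, G. Gong and Z. Liu, \emph{On the stable rank of simple C$^*$-algebras of real rank zero}, arXiv:2612.24204.

\bibitem{BCH} M. Bekka, M. Cowling and P. de la Harpe, \emph{Some groups whose reduced C$^*$-algebra is simple}, Publ. Math. IH\'ES \textbf{80} (1994), 117--134.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear C$^*$-algebras}, arXiv:2307.06480.

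\bibitem{Ch} T. A. Chapman, \emph{Lectures on Hilbert cube manifolds}, CBMS Regional Conf. Ser. in Math. 28, Amer. Math. Soc., 1976.

\bibitem{Da} M. Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. \textbf{122} (2000), 581--597.

\bibitem{EFPRTT} G. A. Elliott, I. Farah, V. Paulsen, C. Rosendal, A. S. Toms and A. T\"ornquist, \emph{The isomorphism relation for separable C$^*$-algebras}, Math. Res. Lett. \textbf{20} (2013), 1071--1080.

\bibitem{ELN2} G. A. Elliott, C. G. Li and Z. Niu, \emph{A simple separable C$^*$-algebra which is not singly generated}, arXiv:2608.13707.

\bibitem{FTT1} I. Farah, A. S. Toms and A. T\"ornquist, \emph{Turbulence, orbit equivalence, and the classification of nuclear C$^*$-algebras}, J. Reine Angew. Math. \textbf{688} (2014), 101--146.

\bibitem{FTT2} I. Farah, A. S. Toms and A. T\"ornquist, \emph{The descriptive set theory of C$^*$-algebra invariants}, Int. Math. Res. Not. (2013), 5196--5226.

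\bibitem{Go} K. R. Goodearl, \emph{Notes on a class of simple C$^*$-algebras with real rank zero}, Publ. Mat. \textbf{36} (1992), 637--654.

\bibitem{Hj} G. Hjorth, \emph{Classification and orbit equivalence relations}, Math. Surveys Monogr. 75, Amer. Math. Soc., 2000.

\bibitem{Ja} B. Jacelon, \emph{A simple, monotracial, stably projectionless C$^*$-algebra}, J. Lond. Math. Soc. \textbf{87} (2013), 365--383.

\bibitem{Ki} E. Kirchberg, \emph{On subalgebras of the CAR-algebra}, J. Funct. Anal. \textbf{129} (1995), 35--63.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

\bibitem{Mo} M. Moradi, \emph{A simple separable nuclear C$^*$-algebra not isomorphic to its opposite}, arXiv:2612.37334.

\bibitem{Na} N. Nawata, \emph{A characterization of the Razak--Jacelon algebra}, arXiv:2008.10235.

\bibitem{OP} J. C. Oxtoby and V. S. Prasad, \emph{Homeomorphic measures in the Hilbert cube}, Pacific J. Math. \textbf{77} (1978), 483--497.

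\bibitem{Rob} L. Robert, \emph{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. \textbf{231} (2012), 2802--2836.

\bibitem{RoBook} M. R{\o}rdam, \emph{Classification of nuclear, simple C$^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002, 1--145.

\bibitem{Ro03} M. R{\o}rdam, \emph{A simple C$^*$-algebra with a finite and an infinite projection}, Acta Math. \textbf{191} (2003), 109--142.

\bibitem{Ro04} M. R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing C$^*$-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.

\bibitem{Sa} M. Sabok, \emph{Completeness of the isomorphism problem for separable C$^*$-algebras}, Invent. Math. \textbf{204} (2016), 833--868.

\bibitem{To1} A. S. Toms, \emph{On the classification problem for nuclear C$^*$-algebras}, Ann. of Math. \textbf{167} (2008), 1029--1044.

\bibitem{To2} A. S. Toms, \emph{An infinite family of non-isomorphic C$^*$-algebras with identical K-theory}, Trans. Amer. Math. Soc. \textbf{360} (2008), 5343--5354.

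\bibitem{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing C$^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 3999--4029.

\bibitem{Vi} J. Villadsen, \emph{On the stable rank of simple C$^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\bibitem{Wa} S. Wassermann, \emph{Subquotients of UHF C$^*$-algebras}, Math. Proc. Cambridge Philos. Soc. \textbf{115} (1994), 489--500.

\bibitem{Zi} J. Zielinski, \emph{The complexity of the homeomorphism relation between compact metric spaces}, Adv. Math. \textbf{291} (2016), 635--645.

\end{thebibliography}

\end{document}
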